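\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\D}{\partial}
\newcommand{\oD}{\mathrm{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Nonlinear Stability and Instability of a Hot Plasma\\ in a Solid Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nguyen and Strauss found a sharp condition, $\cL^0\ge0$, for the spectral stability of symmetric relativistic Vlasov--Maxwell equilibria in a solid torus with a reflecting, conducting wall. They left the nonlinear problem open. We prove that the equilibrium is nonlinearly unstable whenever their condition fails. In fact a growing mode implies nonlinear instability in every smooth bounded three-dimensional domain, without symmetry or monotonicity, and the escape time is the one predicted by the linearization. In the torus we also prove Lyapunov stability under the positivity of an operator that equals $\cL^0$ when energy and angular momentum are the only particle invariants. The results hold for a class of weak solutions that exist globally.
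\end{abstract}

\tableofcontents

\section{Introduction}

The linearized equations describe a perturbed plasma only while the perturbation is small. This paper studies what they imply about the full dynamics of a collisionless plasma in a vessel. Let $\Omega\subset\RR^3$ be a bounded smooth domain with outward normal $n$, and put $\lv=\sqrt{1+|v|^2}$ and $\hat v=v/\lv$. The densities $f^\pm(t,x,v)$ of ions and electrons and the fields $E,B$ solve the relativistic Vlasov--Maxwell system
\begin{equation}\label{RVM}
\begin{gathered}
\D_tf^\pm+\hat v\cdot\nabla_xf^\pm\pm(E+\hat v\times B)\cdot\nabla_vf^\pm=0,\\
\D_tE=\curl B-j,\qquad \D_tB=-\curl E,\qquad \nabla\cdot E=\rho,\qquad\nabla\cdot B=0,
\end{gathered}
\end{equation}
where $\rho=\int(f^+-f^-)\,dv$ and $j=\int\hat v(f^+-f^-)\,dv$. The wall reflects particles specularly and is a perfect conductor:
\begin{equation}\label{BC}
f^\pm(t,x,v)=f^\pm(t,x,v-2(v\cdot n)n),\qquad E\times n=0,\qquad B\cdot n=0\qquad\text{on }\D\Omega.
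\end{equation}
We write $Z=\Omega\times\RR^3$ and $\iint$ for $\int_Z dx\,dv$. A norm without subscript is that of $L^2(\Omega)$. The energy is
$$\mathcal E=\sum_\pm\iint\lv f^\pm+\tfrac12\|E\|^2+\tfrac12\|B\|^2 .$$

The linear theory of symmetric equilibria is well developed. Following Lin and Strauss \cite{LS1,LS3}, Nguyen and Strauss \cite{NS} proved that in a solid torus spectral stability is equivalent to the nonnegativity of a self-adjoint operator $\cL^0$. Zhang \cite{Z} extended this to general axisymmetric domains. Lin \cite{Lin22} obtained exponential trichotomy estimates in the absence of a wall, and Holmer and Zhang \cite{HZ} recently developed his Hamiltonian approach for pinches. Growing modes of nonmonotone equilibria are constructed in \cite{BH}.

Much less is known about the nonlinear problem, which is posed as open in \cite[Section 1.4]{NS}. Guo \cite{Guo99} gave sufficient conditions for nonlinear stability. Nonlinear instability has been proved in one space dimension \cite{GS,LS2}, and for homogeneous equilibria in singular limits \cite{HN}. We know of no such theorem for inhomogeneous Vlasov--Maxwell equilibria in higher dimensions. There are two obstacles. The nonlinear term loses a derivative, and derivatives can grow along particle paths faster than the unstable mode; for this issue in fluids see \cite{BGS,Lin04}. Moreover, grazing reflections can destroy regularity altogether. Our proof uses no derivative of the solution and no estimate on the separation of trajectories.

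\subsection{Equilibria}

By an \emph{equilibrium} we mean a stationary solution of \eqref{RVM}--\eqref{BC} with $E^0=-\nabla\phi^0$, $\phi^0\in C^2(\overline\Omega)$, $B^0\in C^1(\overline\Omega)$ and $0\le f^{0,\pm}\in C^1(\overline Z)$, such that
\begin{equation}\label{decay}
f^{0,\pm}+|\nabla_vf^{0,\pm}|\le C\lv^{-\gamma}\qquad\text{for some }\gamma>3.
\end{equation}
We set
$$\oD^\pm=\hat v\cdot\nabla_x\pm(E^0+\hat v\times B^0)\cdot\nabla_v,\qquad w^\pm=\lv\pm\phi^0+\sup|\phi^0|,\qquad \nu^\pm=(w^\pm)^{-\gamma}.$$
Thus $w^\pm\ge\lv$ and $\oD^\pm w^\pm=0$. We often omit the superscript $\pm$.

The following special case is called a \emph{toroidal equilibrium}. Let $(R,\varphi,x_3)$ be cylindrical coordinates and $\Omega=\{(R-R_0)^2+x_3^2<1\}$ with $R_0>1$. A function or field is \emph{symmetric} if it is invariant under rotations about the $x_3$-axis. We take symmetric $\phi^0,A^0\in C^2(\overline\Omega)$, a constant $\beta$, and
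$$B^0=\curl(A^0e_\varphi)+\frac\beta R\,e_\varphi,\quad f^{0,\pm}=\mu^\pm(e^\pm,p^\pm),\quad e^\pm=\lv\pm\phi^0,\quad p^\pm=R(v_\varphi\pm A^0).$$
The profiles are $C^1$, and on the half-plane $e\ge e_*:=-\sup|\phi^0|$ they satisfy
\begin{equation}\label{mu}
\mu\ge0,\qquad\mu_e<0,\qquad \mu+|\mu_e|+|\mu_p|\le C(1+|e|)^{-\gamma},\qquad\gamma>3.
\end{equation}
This implies \eqref{decay}. The equilibria of \cite{NS} are those with $\beta=0$.

\subsection{Admissible solutions}

Fix $M>\sup f^{0,\pm}$. \emph{Initial data} always satisfy $0\le f^\pm\le M$, $\mathcal E<\infty$, the two divergence equations, and $B\cdot n=0$. A \emph{test function} is a $C^1$ function $\psi(t,x,v)$, specular on $\D\Omega$, with bounded support in $v$. A function $g$, weakly continuous in time, solves the Vlasov equation weakly if, for every test function,
\begin{equation}\label{weak}
\iint g\psi\,\Big|_0^t=\int_0^t\iint g\,\big(\D_t+\hat v\cdot\nabla_x\pm(E+\hat v\times B)\cdot\nabla_v\big)\psi .
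\end{equation}
Weakly continuous fields $E,B\in L^2(\Omega)$ solve the Maxwell equations weakly if
\begin{equation}\label{weakM}
\frac d{dt}\int_\Omega (E\cdot\Phi+B\cdot\Psi)=\int_\Omega (B\cdot\curl\Phi-E\cdot\curl\Psi-j\cdot\Phi)
\end{equation}
for all $\Phi,\Psi\in C^1(\overline\Omega)$ with $\Phi\times n=0$.

\begin{definition}
A global weak solution is \emph{admissible} if $\mathcal E(t)\le\mathcal E(0)$ for all $t\ge0$ and
$$f^\pm=\int_0^M\chi^\pm(t,x,v,\xi)\,d\xi,\qquad0\le\chi^\pm\le1,$$
where $\chi^\pm$ is weak-$*$ continuous in $t$ and, for almost every $\xi$, solves \eqref{weak} with initial value $\one_{\{f^\pm(0)>\xi\}}$.
\end{definition}

The second condition expresses the transport of level sets in a form that survives weak limits, as in the kinetic formulation of conservation laws \cite{LPT}. Every energy-conserving classical solution is admissible, with $\chi=\one_{\{f>\xi\}}$. In Appendix \ref{app-exist} we check that the construction of DiPerna and Lions \cite{DL} and Guo \cite{Guo93} gives an admissible solution for all initial data, and a symmetric one for symmetric data. Uniqueness is not known, so our theorems are stated for \emph{every} admissible solution.

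\subsection{Spaces and operators}

The perturbation is $U=(u^+,u^-,E^1,B^1)$, where $u=f-f^0$, $E^1=E-E^0$ and $B^1=B-B^0$. Put $F^1=E^1+\hat v\times B^1$. The linearized system is
\begin{equation}\label{lin}
(\D_t+\oD^\pm)u^\pm=\mp F^1\cdot\nabla_vf^{0,\pm},\qquad \D_tE^1=\curl B^1-j[u],\qquad\D_tB^1=-\curl E^1,
\end{equation}
with the boundary conditions encoded as in \eqref{weak}--\eqref{weakM}. We consider it in the Hilbert space $X$ with norm
$$\|U\|_X^2=\sum_\pm\iint\frac{|u^\pm|^2}{\nu^\pm}+\|E^1\|^2+\|B^1\|^2.$$
A \emph{growing mode} is a solution $e^{\lambda t}U$ with $U\ne0$ in the complexification of $X$ and $\re\lambda>0$. Let $\Lambda$ be the supremum of $\re\lambda$ over all growing modes, and $\Lambda=0$ if there is none.

A weak solution need not stay in $X$. We measure its distance to the equilibrium by
$$d^2=2\sum_\pm\iint G^\pm(u^\pm)+\|E^1\|^2+\|B^1\|^2,\qquad G(u)=\int_0^u\min\{s/\nu,\,w\}\,ds .$$
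This is finite whenever $\mathcal E$ is. Also $d\le\|U\|_X$, and $\|u\|_{L^1}+\|u\|_{L^2}\le C(d+d^2)$ by \eqref{flat} below. We also use the norm
$$\|U\|_{\rm en}=\sum_\pm\iint\lv|u^\pm|+\|E^1\|+\|B^1\|.$$

For a toroidal equilibrium, let $\cH^\pm$ be the symmetric functions in $L^2(Z,|\mu_e^\pm|\,dx\,dv)$. Given orthogonal projections $\cQ^\pm$ on $\cH^\pm$, define on symmetric functions of $x$
\begin{align*}
\mathcal A_1a&=\Delta a+\sum_\pm\int\mu_e(1-\cQ)a\,dv,\qquad\qquad
\mathcal Ba=-\sum_\pm\int\hat v_\varphi\mu_e(1-\cQ)a\,dv,\\
\mathcal A_2a&=-\Delta a+\frac a{R^2}-\sum_\pm\int\hat v_\varphi\big[R\mu_pa+\mu_e\cQ(\hat v_\varphi a)\big]dv,\qquad
\cL[\cQ]=\mathcal A_2-\mathcal B\mathcal A_1^{-1}\mathcal B^*,
\end{align*}
with Dirichlet conditions for $\mathcal A_1$ and $\mathcal A_2$. Let $\mathcal P^\pm$ be the projection onto $\ker\oD^\pm$, and let $\Pi^\pm$ be the projection onto the functions of $(e^\pm,p^\pm)$. We put
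$$\cL^0=\cL[\mathcal P],\qquad \cL^c=\cL[\Pi].$$
By \eqref{form} below, $\cL^c\le\cL^0$. The main theorem of \cite{NS} states that, for $\beta=0$,
\begin{equation}\label{NSthm}
\begin{gathered}
\text{there is a symmetric growing mode with $u^\pm\in\cH^\pm$ and $E^1,B^1\in L^2$}\\
\text{if and only if }\cL^0\not\ge0 .
\end{gathered}
\end{equation}

\subsection{Main results}

Our first theorem says that $\Lambda$ is the exact growth rate of small nonlinear perturbations.

\begin{theorem}\label{thm-general}
Consider any equilibrium in any bounded smooth domain.

(i) For each $\eta>0$ there are $C_\eta,\delta_\eta>0$ such that every admissible solution satisfies
$$d(t)\le C_\eta e^{(\Lambda+\eta)t}d(0)$$
as long as the right side is at most $\delta_\eta$.

(ii) Let $\Lambda>0$ and $m\ge0$. There are a finite-rank projection $P$ on $X$ and a number $\delta_0>0$ with the following property. Take any sequence of admissible solutions with $0<\epsilon_n=\|U_n(0)\|_X\to0$ and $\inf_n\|PU_n(0)\|_X/\epsilon_n>0$. Then the escape times
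$$T_n=\inf\{t\ge0:\ \|(E_n^1,B_n^1)(t)\|_{H^{-m}(\Omega)}\ge\delta_0\}$$
are finite for large $n$, and
$$\lim_{n\to\infty}\frac{T_n}{|\log\epsilon_n|}=\frac1\Lambda .$$

(iii) If $\Lambda>0$, such data exist. There is a $C^\infty$ perturbation $U_*$, with $u_*^\pm$ compactly supported and $PU_*\neq0$, and there are initial data with $U(0)=\epsilon U_*+o(\epsilon)$ in $X$. If the equilibrium has finite energy, one can take $U(0)=\epsilon U_*$.

If the domain and the equilibrium are symmetric, the same statements hold with solutions, modes and $X$ restricted to symmetric ones.
\end{theorem}

For equilibria of finite energy, a perturbation that is small in every $C^k$ norm therefore produces fields that are large in every negative Sobolev norm. The theorem allows a toroidal magnetic field, nonmonotone or compactly supported profiles, and complex or multiple eigenvalues. Our second theorem is the nonlinear version of \eqref{NSthm}.

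\begin{theorem}\label{thm-torus}
Consider a toroidal equilibrium and symmetric admissible solutions.

(i) If $\beta=0$ and $\cL^0\not\ge0$, then the equilibrium is nonlinearly unstable: $\Lambda>0$ and Theorem \ref{thm-general}(ii),(iii) apply.

(ii) If $\beta=0$ and $\cL^0\ge0$, then Theorem \ref{thm-general}(i) holds with $\Lambda=0$. In particular, the time needed for $d$ to reach any fixed positive value, divided by $|\log d(0)|$, tends to infinity as $d(0)\to0$.

(iii) Let $\beta$ be arbitrary and let the equilibrium have finite energy, as it does if $\gamma>4$. If $\cL^c>0$, then the equilibrium is Lyapunov stable: $\sup_{t\ge0}\|U(t)\|_{\rm en}\to0$ as $\|U(0)\|_{\rm en}\to0$.
\end{theorem}

Parts (i) and (ii) need no hypothesis beyond those of \cite{NS}. They show that $\cL^0\ge0$ is necessary and sufficient for the absence of nonlinear escape in logarithmic time. If $\ker\oD^\pm$ consists of functions of $(e^\pm,p^\pm)$, then $\cL^c=\cL^0$. In that case, for finite energy and $\beta=0$, the sign of the lowest eigenvalue of $\cL^0$ decides Lyapunov stability unless that eigenvalue is zero.

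We do \emph{not} prove that $\cL^0>0$ implies Lyapunov stability in general. When $\cL^0>0$ but $\cL^c\not>0$, spectral stability relies on further particle invariants, for which we know no nonlinear conservation law. There we obtain only (ii).

Our last theorem gives examples. It also shows that the symmetry of the perturbations cannot be dropped from the stability statements, either here or in \cite{NS}.

\begin{theorem}\label{thm-ex}
Let $\mu$ satisfy \eqref{mu} with $\gamma>4$ and be even in $p$, and suppose that $\mu_p(\lv,Rv_\varphi)\not\equiv0$ in $Z$. For $K>0$ consider the toroidal equilibrium $f^{0,\pm}=K\mu$, $E^0=B^0=0$.

(i) If $p\mu_p\ge0$, then $\cL^0\not\ge0$ for large $K$.

(ii) If $p\mu_p\le0$, then $\cL^c>0$ for every $K$, so the equilibrium is Lyapunov stable under symmetric perturbations. For large $K$ it is nonlinearly unstable under general perturbations.
\end{theorem}

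The profiles $\mu=\exp(-e)\,(2\pm p^2/(1+p^2))$ illustrate the two cases.

Section \ref{sec-system} derives a relative energy inequality, in the spirit of Dafermos \cite{Daf}, that holds near an arbitrary equilibrium. Section \ref{sec-stab} proves Theorem \ref{thm-torus}(iii). The use there of many Casimirs together with a Legendre transform comes from Lin and Strauss \cite{LS2} and Guo and Lin \cite{GL}. Section \ref{sec-instab} contains the main step. After rescaling, small weak solutions converge weakly to linear ones, and velocity averaging shows that the energy lost in this limit is constant in time. It therefore cannot compete with a growing mode, and an invariant cone argument finishes the proof. Such cones are classical; see \cite{LW} for a recent application to stars. Energy bounds were used in a different way to overcome a loss of derivatives in \cite{JLL}. Section \ref{sec-ex} treats the examples, and the appendices contain the basic facts about weak solutions.

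\section{The system near an equilibrium}\label{sec-system}

Constants may depend on $\Omega$, $M$ and the equilibrium. Let $\zeta_V(v)=\zeta(|v|/V)$, where $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Put $\tau_V^2=\int_{|v|>V}\lv^{-\gamma}dv$, which tends to zero as $V\to\infty$.

\subsection{Conservation laws}

If $0\le g\le M$, then
\begin{equation}\label{moments}
\Big\|\int g\,dv\Big\|_{L^{4/3}}^{4/3}\le C\iint\lv g,\qquad
\Big\|\int|\nabla_v\zeta_V|\,g\,dv\Big\|^2\le C\iint_{|v|>V}\lv g .
\end{equation}
The first bound is standard. For the second, bound one factor of the square by $CV^2$ and the other by $CV^{-2}\int_{|v|>V}\lv g\,dv$. Hence a cutoff $\zeta_V$ in a bounded test function can be removed; compare \cite{Rein}. In particular, for an admissible solution the two masses are conserved and
\begin{equation}\label{cont}
\frac d{dt}\int_\Omega\rho\,\phi=\int_\Omega j\cdot\nabla\phi\qquad\text{for }\phi\in C^1(\overline\Omega).
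\end{equation}
Using gradients in \eqref{weakM}, we see that the divergence equations and $B\cdot n=0$ persist.

\begin{lemma}\label{lem-energy}
Let $j^0=\curl B^0$. Every admissible solution satisfies
$$\Big[\sum_\pm\iint wf+\tfrac12\|E^1\|^2+\tfrac12\|B^1\|^2\Big]_0^t\le\int_0^t\!\int_\Omega E^1\cdot j^0 .$$
\end{lemma}

\begin{proof}
Up to a constant, the bracket equals $\mathcal E-\int_\Omega(E^0\cdot E+B^0\cdot B-\phi^0\rho)$. Use \eqref{weakM} with $(\Phi,\Psi)=(E^0,B^0)$ and \eqref{cont} with $\phi=\phi^0$. The derivative of the last integral is then $-\int E\cdot j^0$. Finally $\int E^0\cdot j^0=0$, because $\curl E^0=0$ and $E^0\times n=0$.
\end{proof}

\subsection{The relative energy}

Let $u^\flat=\min\{u,w\nu\}$, and let $U^\flat$ be $U$ with $u$ replaced by $u^\flat$. We have $G(u)=u^2/2\nu$ for $u\le w\nu$, and $G(u)=wu-w^2\nu/2$ otherwise. Therefore, for $|u|\le M$,
\begin{equation}\label{flat}
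(u^\flat)^2\le2\nu G(u),\qquad 0\le w(u-u^\flat)\le G(u),\qquad u^2\le CG(u).
\end{equation}
In particular $\|U^\flat\|_X\le d$. Define
$$\chi^0=\one_{\{\xi<f^0\}},\qquad\sigma=\min\Big\{\frac{\xi-f^0}\nu,\,w\Big\},\qquad\overline G=\int_0^M\sigma\,(\chi-\chi^0)\,d\xi .$$
The last integrand is nonnegative. Since $\sigma$ is nondecreasing in $\xi$, we have $\overline G\ge G(u)$, with equality at $t=0$. Next put
$$k=\frac{\nabla_vf^0}\nu+\hat v,\qquad
\ell=\nabla_v(\sigma-w)=\one_{\{\xi<f^0+w\nu\}}\Big[-k+\gamma\,\frac{\xi-f^0}{w\nu}\,\hat v\Big].$$
By \eqref{decay}, $k$ and $\ell$ are bounded. Finally, define
$$W(t)=\sum_\pm\pm\iint\!\int_0^MF^1\cdot\ell\,(\chi-\chi^0)\,d\xi,\qquad N(t)^2=d(0)^2+2\int_0^tW .$$

\begin{lemma}\label{lem-rel}
For every admissible solution and every $t\ge0$,
\begin{equation}\label{rel}
d(t)^2\le2\sum_\pm\iint\overline G+\|E^1\|^2+\|B^1\|^2\le N(t)^2 .
\end{equation}
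Moreover $|W|\le C_0N^2$, so that $N(t+s)\le e^{C_0s}N(t)$ for $t,s\ge0$. The part of $W$ with $|v|>V$ is at most $C\tau_VN^2$ in absolute value.
\end{lemma}

\begin{proof}
Let $z=\int_{\{\xi<f^0+w\nu\}}|\chi-\chi^0|\,d\xi$. Since $|\chi-\chi^0|\le1$,
$$\nu\overline G\ge\int_{\{\xi<f^0+w\nu\}}|\xi-f^0|\,|\chi-\chi^0|\,d\xi\ge z^2/4.$$
Hence
\begin{equation}\label{fluxbound}
\int_0^M|\ell|\,|\chi-\chi^0|\,d\xi\le C\sqrt{\nu\overline G}.
\end{equation}
Also $\overline G\le wf+(f^0)^2/2\nu$, so $\iint\overline G$ is bounded in time and $W$ is well defined.

Fix $\xi>0$. The function $\sigma-w=-(w-(\xi-f^0)/\nu)_+$ is specular and has bounded support. It is a function of the invariants $w$ and $f^0$ of $\oD$. After smoothing the positive part we may use it in \eqref{weak}, and we get
$$\iint(\sigma-w)\chi\,\Big|_0^t=\pm\int_0^t\iint F^1\cdot\ell\,\chi .$$
Integrate in $\xi$. This is justified by \eqref{fluxbound} and the bound $|\sigma-w|\le w+C$. Now
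$$\int_0^M\ell\chi^0\,d\xi=-\nabla_v\frac{(f^0)^2}{2\nu}-f^0\hat v,\qquad\nabla_v\cdot F^1=0.$$
Thus the contribution of $\chi^0$, summed over the species, is $-\int_0^t\int E^1\cdot j^0$. Adding the inequality of Lemma \ref{lem-energy} gives \eqref{rel}. The bounds on $W$ follow from \eqref{fluxbound}, \eqref{rel} and the Cauchy--Schwarz inequality.
\end{proof}

The energy inequality is assumed only from time zero, so $d$ cannot be controlled starting from a later time. The function $N$ can, and we shall work with it instead.

\subsection{Linearization}

Define
$$W_0(U)=\sum_\pm\mp\iint F^1\cdot k\,u ,$$
and let $W_0^V$ be the same expression with $k$ replaced by $\zeta_Vk$. Then $|W_0-W_0^V|\le C\tau_V\|U\|_X^2$.

\begin{lemma}\label{lem-lin}
The system \eqref{lin} defines a strongly continuous group $S(t)$ on $X$, which gives all its weak solutions that are locally bounded in $X$. It satisfies
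\begin{equation}\label{linenergy}
\|S(t)U\|_X^2=\|U\|_X^2+2\int_0^tW_0(S(s)U)\,ds .
\end{equation}
Moreover $\Lambda<\infty$, and $\|S(t)\|\le C_\eta e^{(\Lambda+\eta)t}$ for $t\ge0$ and every $\eta>0$. If $\Lambda>0$, then the spectral projection $P$ for the eigenvalues with real part $\Lambda$ is real, nonzero and of finite rank. There are $\Lambda'\in(0,\Lambda)$, $c>0$ and $l\ge0$ such that, for $t\ge0$,
\begin{equation}\label{gap}
\|S(t)(1-P)\|\le Ce^{\Lambda't},\qquad\|S(t)PU\|_X\ge c(1+t)^{-l}e^{\Lambda t}\|PU\|_X .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem-transport}, $-\oD^\pm$ generates a unitary group on $L^2(Z,dx\,dv/\nu^\pm)$. The Maxwell operator is skew-adjoint on $H_0(\curl)\times H(\curl)$, and the test fields in \eqref{weakM} form a core. By \eqref{decay}, the two coupling terms in \eqref{lin} are bounded on $X$. This gives the group and \eqref{linenergy}. Uniqueness for the uncoupled equations shows that weak solutions satisfy Duhamel's formula.

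Let $U_n\rightharpoonup0$ in $X$. By Lemma \ref{lem-avg}, the velocity averages in $W_0^V(S(s)U_n)$ tend to zero strongly in $L^2((0,t)\times\Omega)$. Letting $n\to\infty$ and then $V\to\infty$ in \eqref{linenergy}, we obtain $\|S(t)U_n\|_X^2-\|U_n\|_X^2\to0$. Hence the self-adjoint operator $S(t)^*S(t)-1$ is compact, and the essential norm of $S(t)$ is at most one.

For such a group and each $\omega>0$, the spectrum of the generator in $\{\re\lambda\ge\omega\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. On the complementary spectral subspace the growth bound is less than $\omega$ \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}. The remaining assertions follow.
\end{proof}

\subsection{Growing modes}

\begin{lemma}\label{lem-modes}
(i) A growing mode satisfies $\nabla\cdot E^1=\rho[u]$, and $B^1$ is the curl of a field in $H_0(\curl)$. Moreover $u^\pm=0$ almost everywhere on $\{f^{0,\pm}=0\}$.

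(ii) For a toroidal equilibrium with $\beta=0$, in the symmetric class, $\Lambda>0$ if and only if $\cL^0\not\ge0$.
\end{lemma}

\begin{proof}
Integrating the Vlasov equations in $v$ gives $\lambda\rho[u]=-\nabla\cdot j[u]=\lambda\nabla\cdot E^1$. Faraday's law gives $E^1\in H_0(\curl)$ and $B^1=-\lambda^{-1}\curl E^1$.

Let $\theta$ be a bounded $C^1$ function of $(w,f^0)$ with $\theta u\in L^2(1/\nu)$. Then $(\lambda+\oD)(\theta u)=\mp\theta F^1\cdot\nabla_vf^0$, so
\begin{equation}\label{res}
\re\lambda\,\|\theta u\|_{L^2(1/\nu)}\le\|\theta F^1\cdot\nabla_vf^0\|_{L^2(1/\nu)} .
\end{equation}
Let $\theta$ decrease to the indicator function of $\{f^0=0\}$. On that set $\nabla_vf^0=0$, and (i) follows.

For (ii) we compare our modes with those in \eqref{NSthm}. We have $L^2(1/\nu)\subset L^2(|\mu_e|)$, and by (i) our modes satisfy the divergence equations and $B^1\cdot n=0$. Conversely, if $u\in\cH$, then $u$ is square integrable on bounded sets. We may use \eqref{res} with compactly supported functions of $w$ that increase to $1$, and this gives $u\in L^2(1/\nu)$.
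\end{proof}

Consequently, parts (i) and (ii) of Theorem \ref{thm-torus} follow from Theorem \ref{thm-general}.

\section{Nonlinear stability}\label{sec-stab}

In this section the equilibrium is toroidal and has finite energy, and all solutions are symmetric. We first rewrite the operator. Integration by parts in $v_\varphi$ gives
\begin{equation}\label{ibp}
\int\mu\,\D_{v_\varphi}\hat v_\varphi\,dv=\int\big(|\mu_e|\hat v_\varphi^2-R\hat v_\varphi\mu_p\big)\,dv.
\end{equation}
Completing the square in $\phi$, we find for symmetric $a\in H_0^1(\Omega)$ that
\begin{equation}\label{form}
\begin{aligned}
(\cL[\cQ]a,a)={}&\int_\Omega\Big(|\nabla a|^2+\frac{a^2}{R^2}\Big)+\sum_\pm\iint\mu\,(\D_{v_\varphi}\hat v_\varphi)\,a^2\\
&-\min_{\phi}\Big\{\|\nabla\phi\|^2+\sum_\pm\|(1-\cQ)(\hat v_\varphi a-\phi)\|_{\cH}^2\Big\},
\end{aligned}
\end{equation}
where $\phi$ ranges over the symmetric functions in $H^1_0(\Omega)$.

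\subsection{Invariants}

The cross-section of $\Omega$ is simply connected. So the part of $B^1$ orthogonal to $e_\varphi$ equals $\curl(ae_\varphi)$ for a unique symmetric $a(t)\in H^1_0(\Omega)$, and
\begin{equation}\label{Ba}
\int_\Omega\Big(|\nabla a|^2+\frac{a^2}{R^2}\Big)=\|\curl(ae_\varphi)\|^2\le\|B^1\|^2 .
\end{equation}
By \eqref{weakM}, $\int_0^tE\,ds$ belongs to $H_0(\curl)$ and has curl $B(0)-B(t)$. Hence $\D_ta=-E_\varphi$. In particular $a\in H^1((0,T)\times\Omega)$ for all $T$, and $\|a(t)\|$ is continuous. We shift the momentum and set
$$\tilde\chi^\pm(t,x,v,\xi)=\chi^\pm(t,x,v\mp ae_\varphi,\xi),\qquad g^\pm=\int_0^M\tilde\chi^\pm\,d\xi .$$

\begin{lemma}\label{lem-casimir}
If $\Theta(\xi,p)$ is a Borel function that is bounded below, then $\iint\int_0^M\Theta(\xi,p^\pm)\tilde\chi^\pm\,d\xi$ is independent of time.
\end{lemma}

\begin{proof}
Take smooth symmetric $a_i\to a$ in $H^1((0,T)\times\Omega)$ and put $p_i=p^\pm\pm Ra_i$. This function is specular, and
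$$\big(\D_t+\hat v\cdot\nabla_x\pm(E+\hat v\times B)\cdot\nabla_v\big)p_i=\pm(\D_t+\hat v\cdot\nabla_x)\big(R(a_i-a)\big).$$
Use $\theta(p_i)\zeta_V$ in \eqref{weak} for $\chi(\cdot,\xi)$, where $\theta$ and $\theta'$ are bounded and continuous. Let $i\to\infty$, and then let $V\to\infty$ using \eqref{moments}. We find that $\iint\theta(p^\pm\pm Ra)\chi=\iint\theta(p^\pm)\tilde\chi$ is constant. So for almost every $\xi$ the image under $p^\pm$ of the finite measure $\tilde\chi\,dx\,dv$ is constant. Now integrate $\Theta$ against it.
\end{proof}

Let $\hat e(\xi,p)=\sup\{e\ge e_*:\mu(e,p)>\xi\}$, with the value $e_*$ if the set is empty. Define
$$h=\int_0^M\big(e-\hat e(\xi,p)\big)(\tilde\chi-\chi^0)\,d\xi,\qquad r^\pm=\langle v\mp ae_\varphi\rangle-\lv\pm a\hat v_\varphi .$$
The integrand in $h$ is nonnegative because $\mu_e<0$, and $0\le r\le2|a|$ by convexity. We have
\begin{equation}\label{hform}
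h=eg-\int_0^M\hat e\tilde\chi\,d\xi+\Psi\le wg+\Psi,\qquad\Psi=\int_e^\infty\mu(s,p)\,ds .
\end{equation}
Integration by parts in $v_3$ gives $\iint\Psi=\iint v_3\hat v_3\,\mu<\infty$. Also $\iint\lv g\le\iint(\lv+|a|)f<\infty$ by \eqref{moments}. So every term in \eqref{hform} is integrable. Put
$$\mathcal D^2=\sum_\pm\iint(h+rg)+\tfrac12\|E^1\|^2+\tfrac12\|B^1\|^2,\qquad H=\mathcal D^2+\sum_\pm\mp\iint a\hat v_\varphi(g-\mu).$$

\begin{lemma}\label{lem-H}
We have $H(t)\le H(0)$. For $\theta\in C_c^\infty(\RR^2)$ and either species,
\begin{equation}\label{constraint}
\Big|\iint\theta(e,p)\,(g(t)-\mu)\Big|\le\|\theta\|_\infty\|g(0)-\mu\|_{L^1}+\|\theta_e\|_\infty\mathcal D(t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Here $j^0=e_\varphi\sum\pm\int\hat v_\varphi\mu\,dv$ and $E^1_\varphi=-\D_ta$. Also $\iint wf=\iint(w\mp a\hat v_\varphi+r)g$. Insert these identities in Lemma \ref{lem-energy}, and use \eqref{hform} and Lemma \ref{lem-casimir} with $\Theta=1$ and $\Theta=\hat e$. This gives $H(t)\le H(0)$.

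Now take $\Theta=\theta(\hat e(\xi,p),p)$. The integral $\iint\int\Theta(\tilde\chi-\chi^0)\,d\xi$ is conserved, and initially it is at most $\|\theta\|_\infty\|g(0)-\mu\|_{L^1}$ in absolute value. It differs from $\iint\theta(e,p)(g-\mu)$ by at most $\|\theta_e\|_\infty\iint h$.
\end{proof}

\subsection{Duality}

For real $s$ define
$$h^*(s)=\int_0^s\big(\mu(e-\tau,p)-\mu(e,p)\big)\,d\tau\quad\text{if }|s|\le w/2,\qquad h^*(s)=M|s|\quad\text{otherwise}.$$
Then, pointwise,
\begin{equation}\label{dual}
s(g-\mu)-h\le h^*(s)\le C\nu\,(s^2+|s|^{\gamma+1}),\qquad\lim_{s\to0}\frac{h^*(s)}{s^2}=\frac{|\mu_e|}2 .
\end{equation}
Indeed, the left side equals $\int(s-e+\hat e)(\tilde\chi-\chi^0)\,d\xi$. For $0<s\le w/2$ it is at most
$$\int_\mu^M(s-e+\hat e)_+\,d\xi=\int_0^s\big|\{\xi\in(\mu,M):\hat e>e-\tau\}\big|\,d\tau\le h^*(s).$$
The case $-w/2\le s<0$ is the same with $\xi\in(0,\mu)$, and the case $|s|>w/2$ is trivial. The other two assertions follow from \eqref{mu} and $w=e-e_*$. Taking $s=\mathcal D\operatorname{sgn}(g-\mu)$ we obtain
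\begin{equation}\label{L1}
\|g-\mu\|_{L^1}\le C(\mathcal D+\mathcal D^\gamma).
\end{equation}

\subsection{Proof of stability}

\begin{proof}[Proof of Theorem \ref{thm-torus}(iii)]
Take admissible solutions with $\|U_n(0)\|_{\rm en}\to0$. We must show that $\sup_t\|U_n(t)\|_{\rm en}\to0$.

\emph{Step 1: the initial time.} By \eqref{Ba}, $a_n(0)\to0$ in $H^1$. By \eqref{decay},
\begin{equation}\label{shift}
\big|\,\|g-\mu\|_{L^1}-\|f-f^0\|_{L^1}\big|\le C\|a\|_{L^1}.
\end{equation}
So $g_n(0)\to\mu$ in $L^1$. By \eqref{moments}, $\iint|a_n|f_n\to0$ at $t=0$, and thus $\iint\lv g_n(0)\to\iint\lv\mu$. Scheff\'e's lemma gives $\lv g_n(0)\to\lv\mu$ in $L^1$. At $t=0$ we have $h=\int_\mu^g(e-\hat e)\,d\xi$, so \eqref{hform} and dominated convergence give $\iint h_n(0)\to0$. Therefore $H_n(0)\to0$.

\emph{Step 2: reduction to $a$.} By the energy inequality, $a_n(t)$ is bounded in $H^1_0$ uniformly in $n$ and $t$. It depends on two variables only, so the Gagliardo--Nirenberg inequality gives $\int|a_n|^{\gamma+1}\le C\|a_n\|^2$. Using \eqref{dual} with $s=\pm2a_n\hat v_\varphi$, we get
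\begin{equation}\label{coercive}
\mathcal D_n(t)^2\le2H_n(0)+C\|a_n(t)\|^2 .
\end{equation}

\emph{Step 3: $\sup_t\|a_n(t)\|\to0$.} Suppose that this supremum stays above a positive constant along a subsequence. Choose $\delta_n\to0$ so slowly that
$$\|a_n(0)\|+\sum_\pm\|g_n(0)-\mu\|_{L^1}+|H_n(0)|^{1/2}=o(\delta_n).$$
By continuity there are times $t_n$ with $\|a_n(t_n)\|=\delta_n$. Everything in this step is evaluated at $t_n$. By \eqref{coercive}, $\mathcal D_n=O(\delta_n)$. Along a subsequence, $a_n/\delta_n\to a$ weakly in $H^1_0$, strongly in each $L^q$ with $q<\infty$, and almost everywhere, with $\|a\|=1$. By \eqref{L1} we may also assume $g_n\to\mu$ almost everywhere.

Fix a symmetric $\phi\in C_c^\infty(\Omega)$ and $\theta^\pm\in C_c^\infty(\RR^2)$. By \eqref{constraint}, $\iint\theta^\pm(g_n-\mu)=o(\delta_n)$. By Gauss's law,
$$\tfrac12\|E_n^1\|^2\ge-\delta_n\int_\Omega\nabla\phi\cdot E_n^1-\tfrac12\delta_n^2\|\nabla\phi\|^2=\delta_n\sum_\pm\pm\iint\phi\,(g_n-\mu)-\tfrac12\delta_n^2\|\nabla\phi\|^2 .$$
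Apply \eqref{dual} with $s_n^\pm=\pm(a_n\hat v_\varphi-\delta_n\phi-\delta_n\theta^\pm)$. We obtain
$$o(\delta_n^2)\ge H_n\ge\tfrac12\|B_n^1\|^2+\sum_\pm\iint r_ng_n-\tfrac12\delta_n^2\|\nabla\phi\|^2-\sum_\pm\iint h^*(s_n)-o(\delta_n^2).$$
Divide by $\delta_n^2/2$ and let $n\to\infty$. We use \eqref{Ba} and weak lower semicontinuity for the first term, Fatou's lemma for the second, and \eqref{dual} with dominated convergence for $h^*$. The result is
$$0\ge\int_\Omega\Big(|\nabla a|^2+\frac{a^2}{R^2}\Big)+\sum_\pm\iint\mu(\D_{v_\varphi}\hat v_\varphi)a^2-\|\nabla\phi\|^2-\sum_\pm\|\hat v_\varphi a-\phi-\theta^\pm\|_\cH^2 .$$
The functions $\theta^\pm(e^\pm,p^\pm)$ are dense in the range of $\Pi^\pm$. Optimizing in $\theta^\pm$ and $\phi$, we get $(\cL^ca,a)\le0$ from \eqref{form}. This contradicts $\cL^c>0$.

\emph{Step 4: conclusion.} Now $\sup_t\mathcal D_n\to0$ by \eqref{coercive}. Along any sequence of times the fields converge in $L^2$, and $f_n\to f^0$ in $L^1$ by \eqref{L1} and \eqref{shift}. The energy inequality gives $\limsup\sum\iint\lv f_n\le\sum\iint\lv f^0$. Since $|u|=u+2(f^0-f)_+$, it follows that $\sum\iint\lv|u_n|\to0$.
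\end{proof}

\section{Nonlinear instability}\label{sec-instab}

We return to a general equilibrium. The arguments apply without change in the symmetric class.

\subsection{Limits of small solutions}

\begin{proposition}\label{prop-limit}
Take admissible solutions $U_n$ and times $t_n\ge0$ with $0<\delta_n=N_n(t_n)\to0$. There are a subsequence and $Y_0\in X$ with $\|Y_0\|_X\le1$ such that, for every $s\ge0$,
\begin{align}
\delta_n^{-1}U_n^\flat(t_n+s)&\rightharpoonup Y(s):=S(s)Y_0\quad\text{in }X,\label{lim1}\\
\delta_n^{-2}N_n(t_n+s)^2&\to\|Y(s)\|_X^2+1-\|Y_0\|_X^2 .\label{lim2}
\end{align}
\end{proposition}

\begin{proof}
Shift $t_n$ to zero and work on a fixed interval $[0,T]$; a diagonal argument then covers all $s$. On this interval $N_n\le C\delta_n$. By \eqref{flat} and \eqref{rel}, $U_n^\flat/\delta_n$ is bounded in $X$, $u_n/\delta_n$ is bounded in $L^2(Z)$, and $\|u_n-u_n^\flat\|_{L^1}\le C\delta_n^2$.

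\emph{Step 1: the weak limit.} In the weak sense,
\begin{equation}\label{ueq}
(\D_t+\oD)u_n=\mp\nabla_v\cdot(F_n^1f_n)=\mp F_n^1\cdot\nabla_vf^0\mp\nabla_v\cdot(F_n^1u_n).
\end{equation}
The fields $(E_n^1,B_n^1)$ solve the Maxwell equations with current $j[u_n]=j[u_n^\flat]+O_{L^1}(\delta_n^2)$. So the integrals of $U_n/\delta_n$ against fixed test functions are equi-Lipschitz in time. Along a subsequence, $U_n^\flat(s)/\delta_n$ converges weakly in $X$ to some $Y(s)$ for every $s$. The product $F_n^1u_n$ is $O(\delta_n^2)$ in $L^1$ on bounded sets. Thus $Y$ is a weak solution of \eqref{lin}, and Lemma \ref{lem-lin} gives \eqref{lim1}.

\emph{Step 2: splitting $W$.} Put
$$y=\int_0^M(\xi-f^0)(\chi-\chi^0)\,d\xi .$$
Then $0\le y\le M^2$. Also $y\le C\overline G$, because $|\xi-f^0|\le C|\sigma|$. The formula for $\ell$ shows that $|\ell+k|\le C|\xi-f^0|/(w\nu)$, both for $\xi<f^0+w\nu$ and for larger $\xi$. Since $\int(\chi-\chi^0)\,d\xi=u$, Lemma \ref{lem-rel} gives
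\begin{equation}\label{split}
|W-W_0^V(U)|\le C\tau_VN^2+C_V(\|E^1\|+\|B^1\|)\sum_\pm\Big\|\int\zeta_Vy\,dv\Big\| .
\end{equation}

\emph{Step 3: the last term is negligible.} We have $y=\int(\xi-f^0)\chi\,d\xi+(f^0)^2/2$. If $\psi$ is a test function, so is $(\xi-f^0)\psi$. Using it in the equation for $\chi$, we find that
$$(\D_t+\oD)y_n=\mp\nabla_v\cdot(F_n^1y_n)\mp u_n\,F_n^1\cdot\nabla_vf^0$$
in the weak sense. Now $\iint y_n^2\le M^2\iint y_n\le C\delta_n^2$, while $y_n$ and $u_n$ are uniformly bounded. So Lemma \ref{lem-avg} applies to $y_n/\delta_n$. The averages $\delta_n^{-1}\int\zeta_Vy_n\,dv$ are therefore relatively compact in $L^2((0,T)\times\Omega)$. They are $O(\delta_n)$ in $L^1$, so they tend to zero in $L^2$. Hence the time integral of the last term in \eqref{split} is $o(\delta_n^2)$.

\emph{Step 4: the quadratic term.} By \eqref{ueq} and $f_n\le M$, Lemma \ref{lem-avg} also applies to $u_n/\delta_n$. Each term of $\delta_n^{-2}W_0^V(U_n)$ is thus the product of a weakly convergent field and a strongly convergent velocity average. Let $n\to\infty$ and then $V\to\infty$ in \eqref{split}. We obtain
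$$\delta_n^{-2}\int_0^sW_n\to\int_0^sW_0(Y).$$
The definition of $N$ and \eqref{linenergy} now give \eqref{lim2}.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm-general}(i)]
Choose $T$ with $\max\{1,\|S(T)\|\}<e^{(\Lambda+\eta)T}$. At $s=T$ the limit in \eqref{lim2} is at most $\max\{1,\|S(T)\|^2\}$. Arguing by contradiction, we find $\delta_\eta>0$ such that, for every admissible solution and every $t$,
$$N(t)\le\delta_\eta\quad\Longrightarrow\quad N(t+T)\le e^{(\Lambda+\eta)T}N(t).$$
Iterate this, and use Lemma \ref{lem-rel} between consecutive multiples of $T$. Since $N(0)=d(0)$ and $d\le N$, the claim follows with $C_\eta=e^{C_0T}$.
\end{proof}

\subsection{An invariant cone}

From now on $\Lambda>0$. Put $q(t)=\|PU^\flat(t)\|_X$.

\begin{lemma}\label{lem-cone}
Let $\alpha>0$, $0<\eta<\Lambda$ and $m\ge0$. There are $T>0$ and $\delta\in(0,1)$ with the following property. If an admissible solution satisfies $0<N(t)\le\delta$ and $q(t)\ge\alpha N(t)$ at some time $t$, then
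\begin{gather*}
q(t+T)\ge\tfrac12N(t+T),\qquad N(t+T)\ge e^{(\Lambda-\eta)T}N(t),\\
\sup_{0\le s\le T}\|(E^1,B^1)(t+s)\|_{H^{-m}}\ge\delta N(t).
\end{gather*}
\end{lemma}

\begin{proof}
With the constants in \eqref{gap}, choose $T$ so large that $q_*=c\alpha(1+T)^{-l}e^{\Lambda T}$ satisfies
$$q_*\ge2(1+Ce^{\Lambda'T}),\qquad q_*>\|P\|e^{(\Lambda-\eta)T}.$$
Suppose that no $\delta$ works. For $\delta=1/n$ we obtain solutions and times that violate one of the three conclusions, and we may assume it is always the same one. Apply Proposition \ref{prop-limit}. Since $P$ has finite rank, $q_n(t_n+s)/\delta_n\to\|PY(s)\|_X$. In particular $\|PY_0\|_X\ge\alpha$, and so $\|PY(T)\|_X\ge q_*$.

Let $N_*=\lim N_n(t_n+T)/\delta_n$. By \eqref{lim2} and \eqref{gap},
$$N_*\le1+\|Y(T)\|_X\le1+Ce^{\Lambda'T}+\|PY(T)\|_X\le\tfrac32\|PY(T)\|_X$$
and
$$N_*\ge\|Y(T)\|_X\ge q_*/\|P\|>e^{(\Lambda-\eta)T}.$$
So the first two conclusions hold for large $n$. If the third fails for all $n$, then the fields of $Y$ vanish on $[0,T]$. In that case \eqref{linenergy} gives $\|Y(T)\|_X=\|Y_0\|_X\le1$, which contradicts the last display.
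\end{proof}

\subsection{Proof of instability}

\begin{proof}[Proof of Theorem \ref{thm-general}(ii)]
Let $T_1,\delta_1$ be given by Lemma \ref{lem-cone} for $\alpha=\frac12$ and $\eta=\Lambda/2$. Set $\delta_0=\frac12\delta_1^2e^{-C_0T_1}$.

We have $N_n(0)\le\epsilon_n$. The sequence $(U_n(0)-U_n^\flat(0))/\epsilon_n$ is bounded in $X$ and tends to zero in $L^1$ by \eqref{flat}, so it tends to zero weakly in $X$. Hence, for some $\alpha>0$ and all large $n$,
$$q_n(0)\ge\alpha\epsilon_n\ge\alpha N_n(0),\qquad N_n(0)\ge\alpha\epsilon_n/\|P\| .$$
Fix $\eta\in(0,\Lambda)$, and let $T_2$ and $\delta_2\le\delta_1$ be given by Lemma \ref{lem-cone} for this $\alpha$ and $\eta$. We may assume $\alpha\le\frac12$, so that the lemma can be iterated.

Apply it at the times $0,T_2,2T_2,\dots$, up to the first multiple $t'$ of $T_2$ at which $N_n>\delta_2e^{-C_0T_2}$. For large $n$ we have $t'>0$, and
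$$t'\le T_2+\frac{|\log N_n(0)|}{\Lambda-\eta},\qquad N_n(t')\le\delta_2,\qquad q_n(t')\ge\tfrac12N_n(t').$$
Starting from $t'$, iterate with step $T_1$ until $N_n>\delta_1e^{-C_0T_1}$ for the first time. This takes a time bounded independently of $n$, and at its end $N_n\le\delta_1$ and $q_n\ge\frac12N_n$. By the third conclusion of the lemma, the norm of the fields exceeds $\delta_0$ within a further time $T_1$. Therefore $\limsup T_n/|\log\epsilon_n|\le1/(\Lambda-\eta)$.

On the other hand, $\|(E^1,B^1)\|_{H^{-m}}\le d$, so part (i) gives $\liminf T_n/|\log\epsilon_n|\ge1/(\Lambda+\eta)$. Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}(iii)]
Take an eigenvector whose eigenvalue has real part $\Lambda$. Its real or imaginary part is a nonzero $U$ with $PU=U$. By Lemma \ref{lem-modes}(i) we can approximate $U$ in $X$ by $(u_*^\pm,\tilde E,B_*)$, where
$$u_*^\pm\in C_c^\infty(Z\cap\{f^{0,\pm}>0\}),\qquad \tilde E\in C_c^\infty(\Omega),\qquad B_*\in\curl C_c^\infty(\Omega).$$
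In the symmetric case we average these over rotations. Put $E_*=\tilde E+\nabla\phi$, where $\Delta\phi=\rho[u_*]-\nabla\cdot\tilde E$ and $\phi=0$ on $\D\Omega$. The right side is smooth, and it is small in $H^{-1}$ because $U$ satisfies Gauss's law. So $U_*=(u_*^\pm,E_*,B_*)$ is smooth, satisfies the divergence equations and boundary conditions, and is as close to $U$ as we wish. In particular we can arrange $PU_*\ne0$. For small $\epsilon$ we have $0\le f^0+\epsilon u_*\le M$.

If the equilibrium has infinite energy, we also replace $f^0$ by $\zeta_Vf^0$ in the data and restore Gauss's law by another gradient. This change tends to zero in $X$ as $V\to\infty$, so it is $o(\epsilon)$ for a suitable $V=V(\epsilon)$.
\end{proof}

\section{Examples}\label{sec-ex}

We prove Theorem \ref{thm-ex}. Here $\oD=\hat v\cdot\nabla_x$, $e=\lv$ and $p=Rv_\varphi$.

\subsection{Stable equilibria}

Take $\phi=0$ in \eqref{form} and use \eqref{ibp}. If $p\mu_p\le0$, we get
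$$(\cL^ca,a)\ge\|\nabla a\|^2-2K\iint\frac{p\mu_p}{\lv}\,a^2\ge\|\nabla a\|^2 .$$
So $\cL^c>0$.

\subsection{Unstable equilibria}

By Theorem \ref{thm-general} and Lemma \ref{lem-modes}, it remains to construct growing modes, symmetric in case (i). The mechanism is that of Weibel \cite{W}, and the continuation in $\lambda$ is modeled on \cite{LS1,NS}.

For $\lambda>0$ and real $A,A'\in H_0(\curl)$, put
\begin{gather*}
g_\lambda[A]=(\lambda+\oD)^{-1}\big[(\lambda A-\hat v\times\curl A)\cdot\nabla_v\mu\big],\\
\mathbb B_\lambda(A,A')=\int_\Omega(\lambda^2A\cdot A'+\curl A\cdot\curl A')-2K\iint(\hat v\cdot A')\,g_\lambda[A].
\end{gather*}
If $A\neq0$ and $\mathbb B_\lambda(A,\cdot)=0$, then $(Kg_\lambda[A],-Kg_\lambda[A],-\lambda A,\curl A)$ is a growing mode. In case (i) we restrict the form to symmetric fields.

\begin{lemma}\label{lem-cont}
If $\mathbb B_\lambda(A,A)<0$ for some $\lambda>0$ and some $A$, then there is a growing mode.
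\end{lemma}

\begin{proof}
We first show that $\mathbb B_\lambda$ is a symmetric bilinear form. By density we may take $A,A'\in C_c^\infty(\Omega)$. Let $L=\hat v\cdot A$ and $L'=\hat v\cdot A'$, and let $\mathcal R=\nabla_vp\cdot\nabla_x-\nabla_xp\cdot\nabla_v$ be the generator of rotations. We have $\hat v\times\curl A=\nabla_xL-\oD A$ and $A\cdot\oD\nabla_v\mu=-\nabla_vL\cdot\nabla_x\mu$. Hence
$$(\lambda+\oD)(g_\lambda[A]-A\cdot\nabla_v\mu)=-\mu_e\oD L-\mu_p\mathcal RL .$$
For $C^1$ profiles this holds weakly, by approximation. It follows that
$$\iint L'g_\lambda[A]=-\iint\mu\,A\cdot(\nabla_v^2\lv)A'-\iint\mu_eLL'+\iint L'(\lambda+\oD)^{-1}(\lambda\mu_eL-\mu_p\mathcal RL).$$
The resolvent commutes with $\mu_e$, $\mu_p$ and $\mathcal R$. Its transpose $(\lambda-\oD)^{-1}$ is its conjugate under $v\mapsto-v$. This map preserves $\mu_e$ and $\mathcal R$, and changes the signs of $L$, $L'$ and $\mu_p$. Since $\mathcal R$ is skew, each term is symmetric in $A$ and $A'$.

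Next, $\|g_\lambda[A]\|_{L^2(1/\nu)}\le C(\|A\|+\lambda^{-1}\|\curl A\|)$. So $\mathbb B_\lambda$ is positive for large $\lambda$, and it is norm-continuous in $\lambda>0$. By Lemma \ref{lem-avg}, applied to time-independent functions, the map $A\mapsto\int\hat v\,g_\lambda[A]\,dv$ is compact from $H_0(\curl)$ to $L^2$. Thus $\mathbb B_\lambda$ is a compact perturbation of a coercive form.

Let $\lambda_*$ be the supremum of those $\lambda$ for which $\mathbb B_\lambda\not\ge0$. Then $\mathbb B_{\lambda_*}$ is nonnegative but not coercive, so it has a kernel.
\end{proof}

It now suffices to find $\lambda$ and $A$ with $\iint(\hat v\cdot A)g_\lambda[A]>0$, and then to take $K$ large. Let $\omega$ be a constant unit vector, $b(x)$ a smooth field, $\psi\in C_c^\infty(\Omega)$ and $s>0$. We take
$$A=\psi\,b\cos(\kappa\,\omega\cdot x),\qquad\lambda=\kappa s,\qquad\kappa\to\infty .$$
The source term in $g_\lambda[A]$ is $\kappa\re(e^{i\kappa\omega\cdot x}Q)+O(1)$, where
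$$Q=\psi\big[(s+i\omega\cdot\hat v)\,b\cdot\nabla_v\mu-i(b\cdot\hat v)\,\omega\cdot\nabla_v\mu\big].$$
For every $Q\in L^2(1/\nu)$,
$$\kappa(\kappa s+\oD)^{-1}(e^{i\kappa\omega\cdot x}Q)-\frac{e^{i\kappa\omega\cdot x}Q}{s+i\omega\cdot\hat v}\to0\quad\text{in }L^2(1/\nu).$$
This is a direct computation for $Q\in C_c^\infty(Z)$, and the general case follows by density. Therefore $\iint(\hat v\cdot A)g_\lambda[A]\to\frac12\int_\Omega\psi^2\Gamma_s$, where
$$\Gamma_s(x)=\int\Big[(b\cdot\hat v)\,b\cdot\nabla_v\mu-\frac{(b\cdot\hat v)^2(\omega\cdot\hat v)\,\omega\cdot\nabla_v\mu}{s^2+(\omega\cdot\hat v)^2}\Big]dv$$
is continuous in $x$. Choose $x_0\in\Omega$ at which $\mu_p$ does not vanish identically in $v$. Recall that $\nabla_v\mu=\mu_e\hat v+R\mu_pe_\varphi$.

In case (i) take $\omega=e_3$ and $b=e_\varphi$. Then
$$\Gamma_s(x_0)=\int\Big[R\hat v_\varphi\mu_p+\frac{s^2\hat v_\varphi^2\mu_e}{s^2+\hat v_3^2}\Big]dv .$$
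In case (ii) take $\omega=e_\varphi(x_0)$ and $b=e_3$. Then
$$\Gamma_s(x_0)=\int\hat v_3^2\,\frac{s^2\mu_e-R\hat v_\varphi\mu_p}{s^2+\hat v_\varphi^2}\,dv .$$
In both cases the term containing $\mu_e$ tends to zero as $s\to0$, and the other term is positive and does not decrease. So $\Gamma_s(x_0)>0$ for small $s$. We choose $\psi$ supported near $x_0$ in case (ii), and symmetric and supported near the circle through $x_0$ in case (i). This proves Theorem \ref{thm-ex}.

\appendix

\section{Transport with reflection}

The following lemma is in essence known \cite{BP,Mi}. We prove the version that we use.

\begin{lemma}\label{lem-transport}
Let $E,B\in C([0,T];C^1(\overline\Omega))$ and $g_0\in L^2(Z)$. Then \eqref{weak} has a solution $g\in L^\infty(0,T;L^2(Z))$ with initial value $g_0$. It is unique among solutions that are square integrable on bounded sets. For every bounded Borel function $\Theta$, the function $\Theta(g)$ is a solution with initial value $\Theta(g_0)$. If $\Theta\ge0$, then $\iint\Theta(g(t))=\iint\Theta(g_0)$ for almost every $t$.

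For the equilibrium fields, the solution operators form a strongly continuous unitary group on $L^2(Z)$ and on $L^2(1/\nu)$. This group commutes with multiplication by bounded continuous functions of specular $C^1$ invariants of $\oD$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the differential operator in \eqref{weak}. A test function with $\psi(T)=0$ satisfies $\sup_t\|\psi(t)\|_{L^2}\le\int_0^T\|\mathcal T\psi\|_{L^2}$, since the boundary term vanishes. Existence follows from the Hahn--Banach theorem.

Let $g$ be any solution that is square integrable on bounded sets. Extend the fields across $\D\Omega$ and straighten their $C^1$, volume-preserving flow locally. Up to a null set, $g$ is constant along interior characteristics and equals $g_0$ at $t=0$. At a boundary point with $t>0$ and $v\cdot n\ne0$ the characteristics are transversal. So near such a point $g$ has a trace and Green's formula holds, and \eqref{weak} says exactly that the trace is specular. These properties pass to $\Theta(g)$. Hence $\Theta(g)$ satisfies the weak equation for test functions that vanish near the part of the boundary where $v\cdot n=0$ or $t=0$.

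To remove this restriction, let $\varrho$ be the distance to $\D\Omega$ and multiply a test function by
$$\Big[1-\zeta\Big(\frac{\varrho+(v\cdot\nabla\varrho)^2}\epsilon\Big)\Big]\Big[1-\zeta\Big(\frac{\varrho+t}\epsilon\Big)\Big].$$
This factor is specular. For bounded $v$ its gradient is $O(1/\epsilon)$ and is supported in a set of measure $O(\epsilon^{3/2})$. Since $\Theta(g)$ is bounded, the error tends to zero.

Now test with nonincreasing cutoff functions of $\lv\pm t\|E\|_\infty$. This gives the two inequalities that make up the conservation of $\iint\Theta(g)$. Taking $\Theta(g)=\min\{|g|,1\}$ yields uniqueness.

The same results hold backward in time. For stationary fields we thus get a weakly continuous group of isometries of $L^2(Z)$, which is then strongly continuous. Multiplication by a specular $C^1$ invariant, such as $\nu^{\pm1/2}$, maps solutions to solutions. This gives the last assertions.
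\end{proof}

\section{Velocity averages up to the boundary}

We use the averaging theorem of DiPerna and Lions \cite{DL}. It states that if $g,J,b\in L^2(\RR\times\RR^3\times\RR^3)$ and $\D_tg+\eta\cdot\nabla_zg=\nabla_\eta\cdot J+b$, then $\int\psi(\eta)g\,d\eta\in H^{1/4}(\RR^4)$ for $\psi\in C_c^\infty(\RR^3)$, with the corresponding bound.

\begin{lemma}\label{lem-avg}
Let $g_n,J_n,b_n$ be bounded in $L^\infty(0,T;L^2(\Omega\times\{|v|<V\}))$ for every $V$. Suppose that
$$\D_tg_n+\hat v\cdot\nabla_xg_n=\nabla_v\cdot J_n+b_n$$
holds against all specular test functions that vanish near $t=0$ and $t=T$. If $\psi$ is continuous on $[0,T]\times\overline Z$ with compact support, then the sequence $\int\psi g_n\,dv$ is relatively compact in $L^2((0,T)\times\Omega)$.
\end{lemma}

\begin{proof}
Short time intervals contribute uniformly little, so we may multiply $g_n$ by a cutoff in $t$, $x$ and $|v|$. We treat a neighborhood of a boundary point. The interior case is the same without the reflection.

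Let $z=\Phi(x)$ be boundary normal coordinates, with $z_3$ the distance to $\D\Omega$, and put $\eta=D\Phi(x)\hat v$. The map $(x,v)\mapsto(z,\eta)$ is a diffeomorphism onto its image, and it turns specular reflection into $\eta_3\mapsto-\eta_3$. Moreover $\hat v\cdot\nabla_x-\eta\cdot\nabla_z$ and $\nabla_v$ become smooth combinations of $\eta$-derivatives. Let $\tilde g_n$ be the density of $g_n\,dx\,dv$ in the new variables, extended evenly under $\iota:(z_3,\eta_3)\mapsto(-z_3,-\eta_3)$.

For any $\vartheta\in C_c^\infty(\RR^7)$, the function $\vartheta+\vartheta\circ\iota$ is specular. Since $\iota$ commutes with $\eta\cdot\nabla_z$, the hypothesis gives
$$\Big|\int\tilde g_n(\D_t+\eta\cdot\nabla_z)\vartheta\Big|\le C(\|\vartheta\|_{L^2}+\|\nabla_\eta\vartheta\|_{L^2}).$$
Thus the averaging theorem applies to $\tilde g_n$. These functions have a common compact support, so their averages against smooth functions of $\eta$ are relatively compact in $L^2$. Finally, approximate $\psi$ uniformly by finite sums of products of functions of $(t,z)$ and of $\eta$.
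\end{proof}

\section{Existence of admissible solutions}\label{app-exist}

\begin{proposition}
All initial data give rise to an admissible solution. Symmetric data in a symmetric domain give rise to a symmetric one.
\end{proposition}

\begin{proof}
Let $\mathcal J_i$ denote extension by zero, followed by convolution with a radial mollifier of width $1/i$ and restriction to $\Omega$. It is a self-adjoint contraction on $L^2(\Omega)$ and preserves symmetry. On $[0,i]$ we solve the system in which the force is $\pm(\mathcal J_iE+\hat v\times\mathcal J_iB)$, the current is $\mathcal J_ij$, and the divergence equations are omitted.

Given $(E,B)\in C([0,i];L^2)$, solve the Vlasov equations by Lemma \ref{lem-transport}. Then $0\le f^\pm\le M$ and the masses are conserved, so $\mathcal J_ij(t)$ lies in a fixed compact subset of $L^2$. Now solve the Maxwell equations with this current. By Duhamel's formula, the new fields lie in a fixed compact subset of $C([0,i];L^2)$. Testing with $\lv\zeta_V$ and letting $V\to\infty$ gives
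$$\sum_\pm\iint\lv f^\pm\,\Big|_0^t=\int_0^t\!\int_\Omega\mathcal J_iE\cdot j .$$
So the densities are tight along any convergent sequence of fields. Together with uniqueness in Lemma \ref{lem-transport}, this shows that the map is continuous. Schauder's theorem gives a fixed point $(f_i^\pm,E_i,B_i)$, in the symmetric subspace if we wish. Since $\mathcal J_i$ is self-adjoint, the fixed point conserves $\mathcal E$. By Lemma \ref{lem-transport}, $\chi_i=\one_{\{f_i>\xi\}}$ solves the same Vlasov equation as $f_i$.

The integrals of $\chi_i,E_i,B_i$ against test functions are equi-Lipschitz in time. Along a subsequence they converge for every $t$ to those of weakly continuous limits $\chi,E,B$. Put $f=\int\chi\,d\xi$. Lower semicontinuity gives $\mathcal E(t)\le\mathcal E(0)$. By \eqref{moments} and tightness, $\mathcal J_ij_i\rightharpoonup j$ in $L^{4/3}$, so \eqref{weakM} holds.

For bounded $\theta$, Lemma \ref{lem-avg} applies to $\int\theta(\xi)\chi_i\,d\xi$. Its velocity averages converge strongly, while the mollified fields converge weakly. Hence \eqref{weak} passes to the limit for $\int\theta\chi\,d\xi$. Since $\theta$ is arbitrary, it holds for $\chi(\cdot,\xi)$ for almost every $\xi$. The divergence equations follow from \eqref{cont} and \eqref{weakM}.
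\end{proof}

\end{document}
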